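\documentclass[reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\diam}{diam}

\title{The percolation phase transition under polylogarithmic isoperimetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bond percolation with $p=c/d$, for fixed $c>1$, on $d$-regular graphs of growing degree. We show that there is a unique giant component, with the same density as in the hypercube and in $G(n,c/n)$, as soon as sets of $s\ge d/2$ vertices (up to half of the graph) have edge-boundary much larger than $d\log^a(2+s/d)$ for some $a>1$. No exponent $a<1$ suffices.

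The method also bounds the critical probability of general infinite graphs. We prove that isoperimetric dimension greater than one implies $p_c<1$, answering a question of Benjamini and Schramm from 1996. We prove the conjecture of Easo and Hutchcroft that $p_c=O(1/d)$ for all infinite transitive graphs which are not one-dimensional, and we determine which of these graphs have $p_c=(1+o(1))/d$. The main ingredient is a way of predicting a cut by convex optimisation, which replaces the union bound over all cuts with a union bound over the mistakes of the predictor.
\end{abstract}

\maketitle

\section{Introduction}
Given a graph $G=(V,E)$ and $p\in[0,1]$, the \emph{percolated graph} $G_p$ is the random spanning subgraph of $G$ whose edges, called \emph{open}, are selected independently with probability $p$ each. If $G$ is finite, we write $L_1$ and $L_2$ for the vertex sets of the two largest components of $G_p$. If $G$ is infinite, we write $p_c(G)$ for the threshold above which $G_p$ has an infinite component. For $S\subseteq V$, we denote by $\partial S$ the set of edges with exactly one endpoint in $S$.

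Erd\H{o}s and R\'enyi~\cite{ER} discovered that, for $G=K_n$ and $p=c/n$ with $c>1$, typically $|L_1|=(y+o(1))n$ and $|L_2|=o(n)$. Here $y=y(c)$ is the probability that a Poisson$(c)$ Galton--Watson process never dies out. By the work of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} and of Bollob\'as, Kohayakawa and \L{}uczak~\cite{BKL}, the same holds for the hypercube $Q^d$ at $p=c/d$. Recently, Anastos, Diskin, Lichev and Zhukovskii~\cite{ADLZ} showed that the diameter and the mixing time of the giant in $Q^d_p$ also have their mean-field orders. At the heart of their work is an estimate showing that separating many vertices from the giant is about as unlikely as closing their entire edge-boundary. They suggested that such arguments should extend to other host graphs.

This leads to a basic question: how much expansion does a $d$-regular graph need in order to exhibit the Erd\H{o}s--R\'enyi phase transition at $p=1/d$? Sufficient conditions were found for pseudo-random graphs by Frieze, Krivelevich and Martin~\cite{FKM} and for expanders by Alon, Benjamini and Stacey~\cite{ABS}. Diskin, Erde, Kang and Krivelevich~\cite{DEKK} showed that it suffices to have $|\partial S|\ge C|S|$, with $C$ large, for all $|S|\le |V|/2$. Linear boundaries appear for a reason. The sprinkling argument of~\cite{AKS}, which also underlies~\cite{ADLZ}, takes a union bound over all ways of dividing certain components into two classes, and the number of these divisions is exponential in the volume. Hosts in which large sets have small boundary have been treated one family at a time, see for example~\cite{ABS,Kes,Pen,ST}.

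Our first main result shows that a boundary slightly larger than logarithmic is enough. Throughout, we write $\Log x:=\log_2(2+x)$.

\begin{theorem}\label{th: main}
Fix $c>1$ and $a>1$, let $p=c/d$ and let $\omega=\omega(d)\to\infty$. Let $G$ be a $d$-regular graph such that
\begin{equation}\label{eq: iso}
|\partial S|\ge \omega d\,\Log^a(|S|/d)\qquad\text{for every finite $S\subseteq V$ with $d/2\le |S|\le |V|/2$.}
\end{equation}
\begin{enumerate}[label=\upshape(\alph*)]
\item If $G$ has $n<\infty$ vertices, then \whp\footnote{That is, with probability $1-o(1)$. All asymptotics are for $d\to\infty$.} $|L_1|=(y+o(1))n$ and $|L_2|=o(n)$.
\item If $G$ is infinite, then each vertex lies in an infinite component with probability $y+o(1)$. In particular, $p_c(G)=(1+o(1))/d$.
\end{enumerate}
\end{theorem}

No symmetry is assumed. The hypercube satisfies \eqref{eq: iso} by Harper's inequality, and so does every graph with $|\partial S|/|S|\to\infty$ uniformly over $|S|\le|V|/2$.

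The theorem is false for every $a<1$. To see this, let $j\to\infty$, place $m=\lceil\e^{3cj}\rceil$ cliques of order at least $10j$ around a cycle, all of the same order, and join consecutive cliques by $j$-regular bipartite graphs. Every set in \eqref{eq: iso} has $\Omega(jd)$ boundary edges while $\Log(n/d)=O(j)$, so \eqref{eq: iso} holds with $\omega=\Omega(j^{1-a})$. However, each of the $m$ junctions is completely closed with probability at least $\e^{-2cj}$, and therefore \whp\ $|L_1|=o(n)$. The assumption $\omega\to\infty$ cannot be dropped either, as Theorem~\ref{th: transitive} below shows.

Under weak isoperimetry, even the existence of a phase transition is a well-known problem. An infinite graph has \emph{isoperimetric dimension greater than} $D$ if $|\partial S|=\Omega(|S|^{1-1/D'})$ for some $D'>D$ and all finite $S$. In 1996, Benjamini and Schramm~\cite[Question~2]{BS} asked whether dimension greater than $1$ implies $p_c<1$. Kozma~\cite{Koz} and Teixeira~\cite{Tei} gave positive answers under additional geometric assumptions. Duminil-Copin, Goswami, Raoufi, Severo and Yadin~\cite{DGRSY} settled the case of bounded degree and dimension greater than $4$. Easo, Severo and Tassion~\cite{EST} then proved that $p_c<1$ for uniformly transient graphs, which covers dimension greater than $2$. As far as we know, the range between $1$ and $2$ had remained open. Our second result answers the question in a stronger, quantitative form.

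\begin{theorem}\label{th: universal}
For every $a>1$ there is a constant $C=C(a)$ with the following property. Let $G$ be an infinite, locally finite graph of minimum degree at least $d\ge1$, and suppose that, for some $\kappa>0$, we have $|\partial S|\ge\kappa\Log^a(|S|/d)$ for every finite non-empty $S\subseteq V$. Then
\[p_c(G)\le 1-\e^{-C/\kappa}.\]
In particular, every graph of isoperimetric dimension greater than $1$ satisfies $p_c<1$.
\end{theorem}

Since $C$ does not depend on the degrees, the bound is also informative when they are large. For infinite vertex-transitive graphs which are not one-dimensional, $p_c<1$ was proved in~\cite{DGRSY}, and Panagiotis and Severo~\cite{PS} bounded $p_c$ away from $1$ uniformly over Cayley graphs. Easo and Hutchcroft~\cite{EH} conjectured that in fact $p_c=O(1/d)$, where $d$ is the degree. Spanos and Tointon~\cite{ST} confirmed this for spread-out graphs of polynomial growth, for which $p_c=(1+o(1))/d$. Finite transitive graphs of bounded degree were treated by Hutchcroft and Tointon~\cite{HT}. We prove the conjecture and identify the only obstruction to the mean-field threshold. Set
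\[\lambda_*(G):=\min\{|\partial S|: S\text{ finite},\ d/2\le|S|\le|V|/2\}.\]

\begin{theorem}\label{th: transitive}
Let $G$ be a connected vertex-transitive graph of degree $d$.
\begin{enumerate}[label=\upshape(\alph*)]
\item If $G$ is infinite and not quasi-isometric to $\mathbb Z$, then $p_c(G)\le C/d$ for an absolute constant $C$. Along any sequence of such graphs with $d\to\infty$, we have $dp_c(G)\to1$ if and only if $\lambda_*(G)/d\to\infty$.
\item Fix $c>1$ and $a>1$, and let $p=c/d$ with $d\to\infty$. If $G$ has $n$ vertices and diameter $O\big((n/d)/\Log^a(n/d)\big)$, then $|L_1|=(y+o(1))n$ holds \whp\ if and only if $\lambda_*(G)/d\to\infty$.
\end{enumerate}
\end{theorem}

The Cartesian product of a large clique with $\mathbb Z^2$ is a typical example in which $\lambda_*/d$ stays bounded. Our proof of Theorem~\ref{th: transitive} uses neither Gromov's theorem nor any other structure theory of groups.

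Behind Theorem~\ref{th: main} lies the fact that $G_p$ inherits the cuts of $G$. For disjoint sets $A,B\subseteq V$, let $\lambda(A,B)$ be the minimum of $|\partial S|$ over finite sets $S$ with $A\subseteq S\subseteq V\setminus B$. The next result is a counterpart, for general hosts, of the large deviation and expansion estimates in~\cite{ADLZ}.

\begin{theorem}\label{th: cuts}
Fix $c>1$ and $a>1$, and let $p=c/d$. There are constants $k,\eps>0$ such that the following holds for every $d\ge k^2$ and every finite $d$-regular graph $G$ satisfying \eqref{eq: iso} with $\omega=k$. If $A,B\subseteq V$ are disjoint and $|A|,|B|\ge k$, then, with probability at least $1-\exp(-\eps\lambda(A,B)/d)$, the graph $G_p$ contains at least $\eps\lambda(A,B)/d$ edge-disjoint paths between $A$ and $B$.
\end{theorem}

Both bounds are best possible up to the value of $\eps$, as one sees by looking at a minimum cut.

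Predicting the labels of the vertices of a graph by minimising an energy, and bounding the number of mistakes by the size of the cut, is an idea from online learning. It is due to Herbster and Pontil~\cite{HP} for the Dirichlet energy and to Herbster and Lever~\cite{HL} for $\ell^q$ energies. Our contributions are an energy which increases by a fixed amount at every mistake under isoperimetry alone, and its coupling with an exploration of $G_p$. Finally, we leave open the borderline case $a=1$ of Theorems~\ref{th: main} and~\ref{th: universal}.

\vspace{1em}
\noindent\textbf{Organisation.} Section~\ref{s: outline} sketches the proofs, and Section~\ref{s: prelim} contains notation and auxiliary lemmas. The predictor is constructed in Section~\ref{s: predict}. We prove Theorem~\ref{th: universal} in Section~\ref{s: universal}, Theorems~\ref{th: main} and~\ref{th: cuts} in Section~\ref{s: sharp}, and Theorem~\ref{th: transitive} in Section~\ref{s: transitive}.

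\section{Outline of the proofs}\label{s: outline}
We begin with Theorem~\ref{th: universal}. Suppose that no open path joins $A$ to $B$, and let $K$ be the set of vertices reached from $A$. Give label $1$ to the vertices in $K$ and label $0$ to the others. Initially we know the labels on $A\cup B$ only. We interpolate the known labels by a function $h$ of least energy, and take a level set $S$ of $h$ as our guess for $K$. If some edge of $\partial S$ is open, then its two endpoints have the same label, so the guess is wrong at one of them. A single bit tells us which one, and we update the guess.

Suppose that every mistake raises the minimal energy by $\Omega(\kappa)$. After $m$ mistakes, the guess has $\Omega(\kappa m)$ boundary edges. The procedure ends only when all of these are closed, and by then it has met just $m$ open edges. For a fixed sequence of $m$ bits, this has probability $2^{O(m)}(1-p)^{\Omega(\kappa m)}$. Hence we can afford a union bound over all sequences.

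Everything thus depends on the choice of the energy. For the Dirichlet energy, the increment is an effective conductance, so this choice is limited to transient graphs. The total variation $\sum_e|\nabla_eh|$ has the right order of magnitude, but it may not increase at all, since a minimum cut can slide along a corridor. We use $\sum_e\Phi(\nabla_eh)$, where $\Phi(t)$ is within a factor of two of $|t|$ and $\Phi''(t)$ is of order $1/(t\log^b(1/t))$ for small $t>0$. These two requirements are compatible exactly when $b>1$, which explains the range of $a$. The increment is estimated in Proposition~\ref{prop: predictor}.

For Theorem~\ref{th: main}, one bit per vertex is too expensive, because $c$ may be close to $1$. Instead of a single open edge, we look for an open connected set with $k$ vertices on each side of the guess. Its label still costs one bit, but now raises the energy by $\Omega(kd)$. The difficulty is that each attempt to find such a set must succeed with probability bounded below independently of $k$, although earlier attempts may have used up the vertices near $\partial S$. We find on each side a large subset in which the exploration is uniformly supercritical (Lemma~\ref{l: core}), and we join the two subsets by a sprinkled path of bounded length.

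Theorem~\ref{th: transitive} follows from Theorems~\ref{th: main} and~\ref{th: universal} together with an elementary bound on the growth of transitive graphs.

\section{Preliminaries}\label{s: prelim}
\subsection{Notation}
All graphs are simple and locally finite. For $S\subseteq V$, we set $\|S\|:=\min\{|S|,|V\setminus S|\}$. We fix an orientation of every edge $e=xz$ and write $\nabla_eh:=h(z)-h(x)$ for $h:V\to\mathbb R$. Note that $e\in\partial\{h>s\}$ for a set of levels $s$ of measure $|\nabla_eh|$. In a $d$-regular graph, $Ph(x)$ is the average of $h$ over the neighbours of $x$.

Since $\Log x\ge1$ for $x\ge 0$, our hypotheses become weaker as $a$ decreases. We therefore assume from now on that $a\in(1,2]$.

\subsection{Auxiliary graph-theoretic results}
The first lemma is the inequality of Coulhon and Saloff-Coste~\cite{CSC}. For the version for all transitive graphs, see~\cite{LMS,TT}.

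\begin{lemma}\label{l: CSC}
There is an absolute constant $c_0>0$ with the following property. Let $G$ be a connected vertex-transitive graph, let $S$ be a finite non-empty set with $|S|\le|V|/2$, and let $r$ be the least radius of a ball with at least $2|S|$ vertices. Then $|\partial S|\ge c_0|S|/r$.
\end{lemma}

The second lemma says that every set contains a large subset on which a random walk is killed at a low rate. Its proof uses a discrete variant of the Alt--Caffarelli functional~\cite{AC}.

\begin{lemma}\label{l: core}
Let $G$ be $d$-regular, let $\eta\in(0,1/2)$, and let $Y'\subseteq Y\subseteq V$ with $Y\setminus Y'$ and $\partial Y$ finite. There is a function $\psi:V\to\{0\}\cup[\eta,1]$, equal to $1$ on $Y'$ and to $0$ outside $Y$, such that
\[P\psi\ge(1-\eta)\psi\ \text{ on }Y\setminus Y'\qquad\text{and}\qquad|\{x\in Y:\psi(x)=0\}|\le\frac{2|\partial Y|}{\eta d}.\]
\end{lemma}
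\begin{proof}
Among the functions $\psi:V\to[0,1]$ with the prescribed values outside $Y\setminus Y'$, choose one minimising the lower semicontinuous functional
\[\frac1d\sum_{e\in E}(\nabla_e\psi)^2+\sum_{x\in Y\setminus Y'}\Big(\eta(1-\psi(x)^2)-\frac\eta2\mathbf 1_{\psi(x)=0}\Big).\]
All summands are non-negative, each zero of $\psi$ in $Y$ contributes $\eta/2$, and the value at $\mathbf 1_Y$ is $|\partial Y|/d$. This bounds the number of zeros.

Fix $x\in Y\setminus Y'$. As a function of $r=\psi(x)$, the functional is $(1-\eta)r^2-2rP\psi(x)-\frac\eta2\mathbf 1_{r=0}$ plus a constant. If $r>0$, then $r=\min\{1,P\psi(x)/(1-\eta)\}$, and so $P\psi(x)\ge(1-\eta)r$. If $0<r<1$, comparison with the value at $0$ gives $(1-\eta)r^2\ge\eta/2$, whence $r\ge\eta$.
\end{proof}

\subsection{Auxiliary results on percolation}

\begin{lemma}\label{l: local}
Fix $c>1$, let $p=c/d$, and let $k\to\infty$ with $k^2=o(d)$. Let $G$ be $d$-regular, and let $\cB$ be the set of vertices in components of $G_p$ of order at least $k$. Then $\PP(u\in\cB)=y(c)+o(1)$ uniformly in $u\in V$. Moreover, for every finite $T\subseteq V$ with $|T|\ge d/2$, \whp\ $|\cB\cap T|=(y(c)+o(1))|T|$.
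\end{lemma}
\begin{proof}
Until it finds $k$ vertices, a breadth-first search from $u$ can be coupled between Galton--Watson processes with offspring distributions $\mathrm{Bin}(d-k,p)$ and $\mathrm{Bin}(d,p)$. Both reach total size $k$ with probability $y(c)+o(1)$, which gives the first statement.

For a closed edge $e$, let $\Delta_e\le2k$ be the increase of $|\cB\cap T|$ when $e$ is opened. A vertex of $T\setminus\cB$ is affected by at most $kd$ edges, so $\sum_{e\text{ closed}}\Delta_e\le kd|T|$. By the Efron--Stein inequality, $\mathrm{Var}|\cB\cap T|\le p\,\EE\sum_{e\text{ closed}}\Delta_e^2\le2ck^2|T|=o(|T|^2)$.
\end{proof}

We also need the following criterion, see Duminil-Copin and Tassion~\cite{DT}.

\begin{lemma}\label{l: DT}
Let $G$ be an infinite connected vertex-transitive graph, let $S$ be a finite set and let $u\in S$. If
\[\varphi_p(u,S):=p\sum_{xz\in\partial S,\ x\in S}\PP(u\text{ and }x\text{ are connected in }G_p[S])<1,\]
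then $p\le p_c(G)$.
\end{lemma}

\section{Predicting a cut}\label{s: predict}
This section is deterministic. A \emph{labelling} is a pair $F=(F_0,F_1)$ of disjoint non-empty vertex sets with $V\setminus F_0$ finite. The vertices in $F_i$ have \emph{label} $i$. We say that $F'$ \emph{extends} $F$ if $F_0\subseteq F_0'$ and $F_1\subseteq F_1'$, and we set $\lambda(F):=\lambda(F_1,F_0)$.

\begin{proposition}\label{prop: predictor}
There is a constant $\gamma=\gamma(a)\in(0,1)$ with the following property. Let $k\ge1$ and $\kappa>0$, and let $G$ be a graph of minimum degree at least $d\ge1$ such that
\begin{equation}\label{eq: iso k}
|\partial S|\ge\kappa\Log^a(\|S\|/d)\qquad\text{for every finite $S$ with $\|S\|\ge k$.}
\end{equation}
Then one can assign to every labelling $F$ with $|F_0|\ge k$ a number $\cE(F)$ and a set $S(F)$ so that:
\begin{enumerate}[label=\upshape(\alph*)]
\item $\lambda(F)\le\cE(F)\le2\lambda(F)$;
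\item $F_1\subseteq S(F)\subseteq V\setminus F_0$ and $|\partial S(F)|\le6\lambda(F)$;
\item if $F'$ extends $F$ and $|F_0'\cap S(F)|+|F_1'\setminus S(F)|\ge k$, then $\cE(F')\ge\cE(F)+\gamma\kappa$.
\end{enumerate}
\end{proposition}

In this section, the implicit constants depend only on $a$.

\subsection{The energy}
Set $b:=(1+a)/2$ and $\Lambda(t):=\log(\e^2/t)$. For $t\in[-1,1]$, define
\[\Phi(t):=\int_0^{|t|}\big(1+\Lambda(r)^{1-b}\big)\,\mathrm dr,\qquad\text{so that}\qquad|t|\le\Phi(t)\le2|t|.\]
For $t\in(0,1]$, we have $\Phi''(t)=(b-1)/(t\Lambda(t)^b)$, which is decreasing since $\Lambda(t)\ge2>b$. Hence $\Phi(t)-\Phi''(T)t^2/2$ is convex on $[-T,T]$ for every $T\in(0,1]$.

Let $v,v'\in[-1,1]$ with $\alpha:=|v-v'|>0$. Taking $T=\max\{|v|,|v'|\}$, which lies in $[\alpha/2,\alpha+|v|]$, we obtain
\begin{equation}\label{eq: convexity}
\Phi(v)+\Phi(v')-2\Phi\Big(\frac{v+v'}2\Big)\ge\frac{\alpha^2}4\Phi''(T)\ge\frac{b-1}{4\Lambda(\alpha/2)^b}\cdot\frac{\alpha^2}{\alpha+|v|}.
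\end{equation}

A function $h:V\to[0,1]$ is \emph{admissible} for $F$ if it equals $i$ on $F_i$ for $i\in\{0,1\}$. Its \emph{energy} is $\cE(h):=\sum_e\Phi(\nabla_eh)$. Only finitely many values of $h$ are free, so we may fix an admissible function $h_F$ of least energy. We set $\cE(F):=\cE(h_F)$.

The indicator function of a minimum cut shows that $\cE(F)\le2\lambda(F)$. On the other hand,
\[\cE(F)\ge\sum_e|\nabla_eh_F|=\int_0^1|\partial\{h_F>s\}|\,\mathrm ds\ge\lambda(F).\]
This proves (a). It also provides a level $s\in[1/3,2/3]$ with $|\partial\{h_F>s\}|\le3\cE(F)$. We set $S(F):=\{h_F>s\}$, and (b) follows.

We need one consequence of minimality. Let $W$ be a set of unlabelled vertices. Replacing $h_F$ by $0$ on $W$ gives an admissible function whose energy on the edges meeting $W$ is at most $2|\partial W|$. Therefore
\begin{equation}\label{eq: minimality}
\sum_{e:\,e\cap W\neq\varnothing}|\nabla_eh_F|\le2|\partial W|.
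\end{equation}

\subsection{Proof of Proposition \ref{prop: predictor}(c)}
Write $h=h_F$, $h'=h_{F'}$ and $f=|h'-h|$. Then $f=0$ on $F_0\cup F_1$. By the choice of $S(F)$, we have $f\ge1/3$ on at least $k$ vertices. For $s\in[0,1/3)$, set
\[W_s:=\{f>s\},\qquad N(s):=\|W_s\|,\qquad\ell(s):=|\partial W_s|,\qquad \ell_-(s):=\min_{0\le s'\le s}\ell(s').\]
The set $W_s$ is finite and contains no vertex labelled by $F$, and $N(s)\ge k$. By \eqref{eq: iso k}, the quantity
\[M(s):=\max\{\ell_-(s),\ \kappa\Log^a(N(s)/d)\}\]
satisfies $\kappa\le M(s)\le\ell(s)$. First, we find a window of levels on which $M$ does not vary much. Set $q:=2a/(a-b)$.

\begin{claim}\label{cl: window}
There are $s_0$, $g\in(0,1)$, $N^*\ge0$ and $M\ge\kappa$, with $[s_0-2g,s_0+2g]\subseteq(0,1/3)$, such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item $g=\Omega((\kappa/M)^{1/q})$;
\item $\ell(s)\ge M$ on an interval $I\subseteq[s_0-g,s_0+g]$ of length $g$;
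\item $\ell_-(s_0-2g)=O(M)$;
\item at most $N^*$ vertices $x$ have $f(x)\in(s_0-2g,s_0+2g]$, and $\kappa\Log^a(N^*/d)=O(M)$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $J=(1/6,1/3)$ if $|W_{1/6}|\le|V|/2$, and let $J=(0,1/6)$ otherwise. In the first case $N(s)=|W_s|$ on $J$, and in the second case $N(s)=|V\setminus W_s|$ on $J$. Either way, $N$ is monotone on $J$.

Let $\xi(s)$ be the distance from $s$ to the nearer endpoint of $J$. Choose $s_0\in J$ at which $\xi(s)^qM(s)$ is at least half of its supremum over $J$, and set $g=\xi(s_0)/4$ and $M=M(s_0)$. Comparison with the midpoint of $J$ gives (i).

Both terms in the definition of $M(s)$ are monotone on $J$ and at most $\ell(s)$. One of them equals $M$ at $s_0$, so it is at least $M$ on one side of $s_0$. This gives (ii).

If $|s-s_0|\le2g$, then $\xi(s)\ge\xi(s_0)/2$, and hence $M(s)\le2^{q+1}M$. This gives (iii), and also (iv) with $N^*=\max\{N(s_0-2g),N(s_0+2g)\}$.
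\end{proof}

Set $\tau:=g/(24(1+N^*/d))$. Call an edge \emph{steep} if $|\nabla_ef|\ge\tau$, and \emph{flat} otherwise. Let $E'$ be the set of steep edges meeting $W:=W_{s_0-2g}$. Next, we show that these edges carry a large variation.

\begin{claim}\label{cl: steep}
We have $\sum_{e\in E'}|\nabla_ef|\ge gM/6$.
\end{claim}
\begin{proof}
Call a vertex \emph{flat} if at least half of its edges are flat. Let $X$ be the set of flat vertices whose $f$-value is within $\tau$ of $I$. Let $X_0\subseteq X$ be a maximal subset whose $f$-values differ pairwise by at least $2\tau$.

Every vertex of $X_0$ is joined by flat edges to at least $d/2$ vertices. These sets of neighbours are pairwise disjoint, and their $f$-values lie in $(s_0-2g,s_0+2g)$. Thus $|X_0|\le2N^*/d$. The levels within $\tau$ of $f(X)$ are within $3\tau$ of $f(X_0)$, so they have measure at most $12\tau N^*/d\le g/2$. Let $I'$ consist of the remaining levels in $I$.

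If a flat edge belongs to $\partial W_s$ for some $s\in I'$, then the values at its endpoints are within $\tau$ of $s$. Hence these endpoints lie in $W$ and are not flat. A vertex which is not flat has more steep edges than flat ones, so there are at most $2|E'|$ such flat edges. Therefore
\[\frac{gM}2\le\int_{I'}\ell(s)\,\mathrm ds\le\sum_{e\in E'}|\nabla_ef|+2\tau|E'|\le3\sum_{e\in E'}|\nabla_ef|.\qedhere\]
\end{proof}

Set $\alpha_e:=|\nabla_eh'-\nabla_eh|\ge|\nabla_ef|$. By Claim~\ref{cl: steep}, $\Sigma:=\sum_{e\in E'}\alpha_e\ge gM/6$. By (iii), there is $s'\le s_0-2g$ with $\ell(s')=O(M)$. Since $W\subseteq W_{s'}$, applying \eqref{eq: minimality} to $W_{s'}$ gives $\sum_{e\in E'}|\nabla_eh|=O(M)$. By the Cauchy--Schwarz inequality,
\[\sum_{e\in E'}\frac{\alpha_e^2}{\alpha_e+|\nabla_eh|}\ge\frac{\Sigma^2}{\Sigma+O(M)}=\Omega(g^2M).\]

The function $(h+h')/2$ is admissible for $F$, so its energy is at least $\cE(h)$. We use \eqref{eq: convexity} on $E'$, where $\alpha_e\ge\tau$, and the convexity of $\Phi$ on all other edges. This yields
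\[\cE(h')-\cE(h)\ge\cE(h')+\cE(h)-2\cE\Big(\frac{h+h'}2\Big)=\Omega\Big(\frac{g^2M}{\Lambda(\tau/2)^b}\Big).\]
Finally, (i) and (iv) imply that $\Lambda(\tau/2)=O(\log(1/g)+\Log(N^*/d))=O((M/\kappa)^{1/a})$. Using (i) once more,
\[\cE(h')-\cE(h)=\Omega\big(\kappa(M/\kappa)^{1-2/q-b/a}\big)=\Omega(\kappa),\]
since $2/q+b/a=1$. This proves (c). \qed

\section{A universal bound on the critical probability}\label{s: universal}
The following statement applies to finite and infinite graphs alike.

\begin{proposition}\label{prop: universal}
Let $G$ be as in Proposition~\ref{prop: predictor} with $k=1$, and let $p=1-\e^{-\beta}$ with $\beta\ge9/(\gamma\kappa)$. For every labelling $(B,A)$, the probability that $G_p$ has no path between $A$ and $B$ is at most $4\e^{-\beta\lambda(A,B)/4}$.
\end{proposition}
\begin{proof}
Set $\lambda_0=\lambda(A,B)$. For a word $\sigma\in\{0,1\}^m$ with $m\ge0$, consider the following procedure, started from $F=(B,A)$.

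Reveal the unrevealed edges of $\partial S(F)$ one at a time, in a fixed order, until an open edge is found. If there is none, \emph{halt}. If the edge found is the $j$-th open edge so far, give both of its endpoints the label $\sigma_j$, and repeat with the new labelling. If $j>m$, or if one of the endpoints already has the other label, \emph{abort} instead.

Exactly one endpoint of the edge found lies in $S(F)$. Hence Proposition~\ref{prop: predictor}(c) shows that each update increases $\cE(F)$ by at least $\gamma\kappa$. The endpoints of an open edge found earlier have equal labels, so this edge never belongs to $\partial S(F)$ again. Thus, if the procedure halts after exactly $m$ updates, then all edges of the final set $\partial S(F)$ have been revealed to be closed, and
\[|\partial S(F)|\ge\lambda(F)\ge\cE(F)/2\ge(\lambda_0+\gamma\kappa m)/2.\]

For fixed $\sigma$, the states of the successively revealed edges are independent Bernoulli$(p)$ variables. The number $X$ of closed edges between two consecutive open ones satisfies $\EE\e^{\beta X/2}=1+\e^{-\beta/2}\le2$. By Markov's inequality, the procedure halts after exactly $m$ updates with probability at most $2^{m+1}\e^{-\beta(\lambda_0+\gamma\kappa m)/4}$.

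Now suppose that no open path joins $A$ to $B$, and let $K$ be the union of the components meeting $A$. The two endpoints of an open edge are both in $K$ or both outside $K$. So we can run the procedure with the labels given by $\mathbf 1_K$, and no conflict arises. Each update labels a new vertex, so this run halts after some number $m$ of updates. It coincides with the run driven by some word in $\{0,1\}^m$. Since $\e^{-\beta\gamma\kappa/4}\le1/8$, the probability in question is at most
\[\sum_{m\ge0}2^m\cdot2^{m+1}\e^{-\beta(\lambda_0+\gamma\kappa m)/4}\le4\e^{-\beta\lambda_0/4}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th: universal}]
Take $C=9/\gamma$ and $\beta=C/\kappa$. Let $A=\{u\}$ and let $B$ be the complement of a ball around $u$. Then $\lambda(A,B)\ge\kappa$, so $u$ is joined to $B$ with probability at least $1-4\e^{-9/4}>1/2$. Letting the radius grow, we see that $u$ lies in an infinite component with probability at least $1/2$.

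If $G$ has isoperimetric dimension greater than $1$, then the hypothesis holds with $a=2$, $d=1$ and some $\kappa>0$.
\end{proof}

\section{The giant component}\label{s: sharp}
In this section, we fix $c_1>1$ and $\delta>0$. For a $d$-regular graph $G$, let $H_1$, $H_2$ and $H_3$ be independent percolations of $G$ with parameters $c_1/d$, $\delta/d$ and $\delta/d$, respectively. Their union can be coupled as a subgraph of $G_p$ with $p=(c_1+2\delta)/d$.

\begin{proposition}\label{prop: sharp}
There are $k_0,\eps_1>0$, depending only on $a$, $c_1$ and $\delta$, such that the following holds for all $k\ge k_0$ and $d\ge k^2$. Let $G$ be a $d$-regular graph satisfying \eqref{eq: iso} with $\omega=k$, and let $(B,A)$ be a labelling with $|A|,|B|\ge k$. Then the probability that the graph
\[H:=H_1[V\setminus(A\cup B)]\cup H_2\cup H_3\]
has no path between $A$ and $B$ is at most $\exp(-\eps_1\lambda(A,B)/d)$. Moreover, $\lambda(A,B)\ge kd/4$.
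\end{proposition}

If $k\le\|S\|<d/2$, then $|\partial S|\ge kd/2$ and $\Log^a(\|S\|/d)\le2$. Hence \eqref{eq: iso k} holds with $\kappa:=kd/4$. In particular, $\lambda_0:=\lambda(A,B)\ge kd/4$, and Proposition~\ref{prop: predictor} applies.

Choose $\eta\in(0,1/2)$ with $c_1(1-\eta)(1-2\eta)\ge1+\eta$, and set
\[\theta:=\min\{\eta,\delta/c_1\},\qquad\mu:=\theta\eta^2,\qquad r:=\lceil240/\eta\rceil,\qquad\rho:=(1-\e^{-\delta/r})^r(1-\e^{-\mu})^2.\]
None of these constants depends on $k$. We assume that $k_0\ge\max\{16,\eta^{-2},c_1,\delta\}$.

\subsection{A single trial}\label{subsec: trial}
We explore $H$ in a sequence of \emph{trials}. Between trials, we maintain a labelling $F$ extending $(B,A)$ and a set $D$ of unlabelled vertices, called \emph{dead}. Vertices which are neither labelled nor dead are \emph{fresh}. Initially $F=(B,A)$ and $D=\varnothing$. We keep the following invariant:
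\begin{quote}
no edge between two fresh vertices has been revealed in $H_1$, and no edge between a fresh vertex and a labelled vertex has been revealed in $H_2$.
\end{quote}
Let $R$ be the set of edges revealed so far in $H_3$, and set $t:=\lambda(F)/d\ge4$. A trial is performed only when
\begin{equation}\label{eq: budget}
|D|\le t\qquad\text{and}\qquad|R|\le td/2.
\end{equation}

Set $Y_1:=S(F)\setminus D$ and $Y_0:=V\setminus(S(F)\cup D)$. By Proposition~\ref{prop: predictor}(b), we have $F_i\subseteq Y_i$ and $|\partial Y_i|\le7td$. Let $\psi_i$ be the function given by Lemma~\ref{l: core} for $F_i\subseteq Y_i$, and set $U_i:=\{\psi_i>0\}$. Then $F_i\subseteq U_i\subseteq Y_i$, the vertices of $U_i\setminus F_i$ are fresh, and $Z:=V\setminus(U_0\cup U_1)$ satisfies
\[|Z|\le t+28t/\eta\le rt/8.\]
The trial has two steps.

\vspace{0.5em}
\noindent\textbf{Step 1: a short path between $U_0$ and $U_1$.}
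In this step, we work in the graph $G-R$. Every set containing $F_1$ and disjoint from $F_0$ has at least $td/2$ boundary edges in this graph. Set $Q_0:=U_1$, and obtain $Q_{j+1}$ from $Q_j$ by adding all vertices of $Z$ with at least $d/r$ neighbours in $Q_j$.

Suppose that fewer than $td/4$ edges join $Q_j$ to $U_0$. Then more than $td/4$ edges join $Q_j$ to $Z\setminus Q_j$. At most $|Z|d/r\le td/8$ of these end outside $Q_{j+1}$, so $|Q_{j+1}\setminus Q_j|>t/8$. Since $|Z|\le rt/8$, this cannot happen for all $j<r$. Hence there is $j<r$ such that at least $td/4\ge d$ edges join $Q_j$ to $U_0$.

Reveal $d$ of these edges in $H_3$. If one of them is open, let $x_0\in U_0$ and $z\in Q_j$ be its endpoints. As long as $z\notin Q_0$, take the least $j'$ with $z\in Q_{j'}$, reveal in $H_3$ the edges from $z$ to $Q_{j'-1}$, and move $z$ along an open one. If at some point no open edge is found, the trial \emph{fails}.

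There are at most $r$ rounds, and each reveals between $d/r$ and $d$ new edges. Thus at most $rd$ edges are revealed, and with probability at least $(1-\e^{-\delta/r})^r$ we obtain a path in $H_3$ from $x_0\in U_0$ to some $x_1\in U_1$.

\vspace{0.5em}
\noindent\textbf{Step 2: growing the two sides.}
For $i\in\{0,1\}$, we run a search from $x_i$, called \emph{side $i$}. If $x_i\in F_i$, this side is \emph{complete} at once and discovers no vertices. Otherwise, $x_i$ is declared \emph{discovered} and \emph{active}.

In one move, we \emph{process} an active vertex $x$, which then ceases to be active. We reveal in $H_2$ the edges from $x$ to $F_i$, and we reveal in $H_1$ the edges from $x$ to the undiscovered vertices of $U_i\setminus F_i$. The vertices reached by open edges of $H_1$ become discovered and active. The side is \emph{complete} as soon as an open edge of $H_2$ is found or at least $k$ vertices are discovered. It \emph{dies} if it is not complete and has no active vertex. By the invariant, none of the edges examined was revealed before. The two sides examine disjoint sets of edges.

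The sides move in parallel, one move each per round, and a complete side makes no further moves. If both become complete, the trial \emph{succeeds}. As soon as one dies, the trial \emph{fails}, and all vertices processed in this trial are added to $D$.

After a success, all discovered vertices will receive a common label. So in either case no processed vertex remains fresh, and the invariant is preserved.

\begin{lemma}\label{l: trial}
Suppose that \eqref{eq: budget} holds. Conditionally on the past, the trial succeeds with probability at least $\rho$, and the number $X$ of vertices added to $D$ satisfies $\EE[\e^{\mu X/2}\mathbf 1_{\mathrm{fail}}]\le2$.
\end{lemma}
\begin{proof}
Condition on finding a path in Step 1. Run side $i$ on its own, and let $T_i$ be the number of moves after which it dies, with $T_i=\infty$ if it becomes complete. We claim that
\begin{equation}\label{eq: death}
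\EE[\e^{\mu T_i}\mathbf 1_{T_i<\infty}]\le\e^{-\mu}.
\end{equation}
We may assume that $x_i\notin F_i$. Write $\psi=\psi_i$, and let $w$ be the sum of $\psi$ over the active vertices. Define $\Xi:=\e^{-\theta w}$ while the side is not complete, and $\Xi:=0$ afterwards.

Consider a move at $x$, and let $f_x$ be the fraction of the neighbours of $x$ lying in $F_i$. No open edge of $H_2$ is found with probability at most $\e^{-\delta f_x}\le\e^{-c_1\theta(1-\theta)f_x}$. Each undiscovered neighbour $z\in U_i\setminus F_i$ independently multiplies $\e^{-\theta w}$ by a factor with mean
\[1-\frac{c_1}d\big(1-\e^{-\theta\psi(z)}\big)\le\exp\Big(-\frac{c_1}d\theta(1-\theta)\psi(z)\Big).\]
Fewer than $k$ vertices have been discovered. Hence the move multiplies $\Xi$, in expectation, by at most
\[\exp\big(\theta\psi(x)-c_1\theta(1-\theta)(P\psi(x)-k/d)\big).\]
Lemma~\ref{l: core} gives $P\psi(x)\ge(1-\eta)\psi(x)$ and $k/d\le\eta^2\le\eta\psi(x)$. By the choice of $\eta$, the last expression is at most $\e^{-\theta\eta\psi(x)}\le\e^{-\mu}$. Initially $\Xi\le\e^{-\theta\eta}\le\e^{-\mu}$, and $\Xi=1$ when the side dies. Optional stopping now gives \eqref{eq: death}.

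By \eqref{eq: death}, each side becomes complete with probability at least $1-\e^{-\mu}$, independently of the other. This gives the first statement. For the second, note that $X=0$ after a failure in Step 1, while $X\le2\min\{T_0,T_1\}$ after a failure in Step 2.
\end{proof}

\subsection{Proof of Proposition \ref{prop: sharp}}
Define the \emph{cost} of a trial to be $2r+X$, where $X=0$ if the trial succeeds. The total cost of the trials so far is at least $|D|+2|R|/d$.

For a word $\sigma\in\{0,1\}^m$, we perform trials one after another. After the $j$-th success, we give the label $\sigma_j$ to all vertices discovered in that trial. If $j>m$, or if side $1-\sigma_j$ discovered fewer than $k$ vertices, we \emph{abort} instead. Before each trial, we \emph{halt} if the total cost exceeds
\[t_j:=\frac{\lambda_0+\gamma\kappa j}{2d},\]
where $j$ is the number of successes so far.

The vertices discovered by side $1$ lie in $S(F)$, and those discovered by side $0$ lie outside $S(F)$. By Proposition~\ref{prop: predictor}(c), every update of the labelling therefore increases $\cE(F)$ by at least $\gamma\kappa$. Thus, after $j$ updates, $\lambda(F)/d\ge\cE(F)/(2d)\ge t_j$. In particular, \eqref{eq: budget} holds whenever a trial is performed.

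\begin{claim}\label{cl: word}
If $H$ has no path between $A$ and $B$, then, for some $m\ge 0$ and $\sigma\in\{0,1\}^m$, the procedure halts after exactly $m$ successes.
\end{claim}
\begin{proof}
Let $K$ be the union of the components of $H$ meeting $A$. In a successful trial, $x_0$, $x_1$ and all discovered vertices lie in a single component of $H$. Choose the label $\sigma_j$ to be the value of $\mathbf 1_K$ on this component. By induction, $F_1\subseteq K$ and $F_0\cap K=\varnothing$ at all times.

The component therefore avoids $F_{1-\sigma_j}$. So side $1-\sigma_j$ became complete by discovering at least $k$ vertices, and we do not abort. There are finitely many unlabelled vertices, hence finitely many successes. Every trial has cost at least $2r$, so the procedure eventually halts.
\end{proof}

By Lemma~\ref{l: trial} and H\"older's inequality, for every $\nu\in(0,\mu/2)$, each trial satisfies, conditionally on the past,
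\[\EE[\e^{\nu(2r+X)}\mathbf 1_{\mathrm{fail}}]\le\e^{2r\nu}(1-\rho)^{1-2\nu/\mu}\,2^{2\nu/\mu}.\]
Fix $\nu>0$, independent of $k$, for which the right hand side is at most $1-\rho/2$.

Divide the trials into \emph{phases}, each ending with a success or when the procedure halts. Summing over the number of failures in a phase, we find that its cost $\zeta$ satisfies, conditionally on the past,
\[\EE\e^{\nu\zeta}\le\e^{2r\nu}\sum_{i\ge0}(1-\rho/2)^i=\frac{2\e^{2r\nu}}\rho=:C_1.\]
For a fixed word of length $m$, there are at most $m+1$ phases. By Markov's inequality, the procedure halts after exactly $m$ successes with probability at most $C_1^{m+1}\e^{-\nu t_m}$.

Recall that $\kappa=kd/4$ and $\lambda_0\ge kd/4$. Choose $k_0$ so large that $2C_1\e^{-\nu\gamma k_0/8}\le1/2$ and $2C_1\le\e^{\nu k_0/16}$. By Claim~\ref{cl: word}, the probability that $H$ has no path between $A$ and $B$ is at most
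\[\sum_{m\ge0}2^mC_1^{m+1}\e^{-\nu t_m}\le2C_1\e^{-\nu\lambda_0/(2d)}\le\e^{-\nu\lambda_0/(4d)}.\]
Setting $\eps_1=\nu/4$ completes the proof. \qed

\subsection{Proofs of Theorems \ref{th: main} and \ref{th: cuts}}

\begin{proof}[Proof of Theorem \ref{th: main}]
Set $k=\lfloor\min\{\omega,d^{1/3}\}\rfloor$, fix $\delta>0$ with $c_1:=c-2\delta>1$, and couple $H_1\cup H_2\cup H_3\subseteq G_p$.

For $u\in V$, run a breadth-first search from $u$ in $H_1$, revealing one edge at a time and stopping once $k$ vertices are found. Let $A_u$ be the set of vertices found. Every revealed edge meets $A_u$. By Lemma~\ref{l: local}, $|A_u|=k$ with probability $y(c_1)+o(1)$.

We start with (b). Condition on the search from $u$, and suppose that $|A_u|=k$. Let $B$ be the complement of a large ball around $u$. The graph $H$ in Proposition~\ref{prop: sharp}, with $A=A_u$, does not depend on the revealed edges. So $u$ is joined to $B$ with probability at least $1-\e^{-\eps_1k/4}$, whatever the radius. Hence $u$ lies in an infinite component with probability at least $y(c_1)-o(1)$.

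Since $y$ is continuous and $\delta$ is arbitrarily small, this probability is at least $y(c)-o(1)$. Lemma~\ref{l: local} gives the matching upper bound. The statement about $p_c$ follows because $c>1$ is arbitrary and $p_c\ge1/(d-1)$.

We turn to (a). For $u,v\in V$, Harris' inequality gives $|A_u|=|A_v|=k$ with probability at least $y(c_1)^2-o(1)$. If these two sets intersect, then $u$ and $v$ are connected. Otherwise, Proposition~\ref{prop: sharp} connects them with conditional probability at least $1-\e^{-\eps_1k/4}$. Letting $\delta\to0$, we see that the expected number of ordered connected pairs is at least $(y^2-o(1))n^2$.

Let $\cB$ be as in Lemma~\ref{l: local}. The number of connected pairs is at most $|L_1||\cB|+kn$, and \whp\ $|\cB|=(y+o(1))n$. Hence $\EE|L_1|\ge(y-o(1))n$. As $|L_1|\le|\cB|+k$, it follows that \whp\ $|L_1|=|\cB|+o(n)=(y+o(1))n$. Finally, $|L_2|\le\max\{k,|\cB|-|L_1|\}=o(n)$.
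\end{proof}

\begin{proof}[Proof of Theorem \ref{th: cuts}]
We use thinning, as in~\cite[Section~6.1]{ADLZ}. Set $c'=(1+c)/2$, write $c'=c_1+2\delta$ with $c_1>1$ and $\delta>0$, and take $k=\lceil k_0\rceil$. Obtain $G_{c'/d}$ from $G_p$ by deleting each edge independently with probability $1-c'/c$. Let $\lambda=\lambda(A,B)$.

Suppose that $G_p$ has fewer than $\eps\lambda/d$ edge-disjoint paths between $A$ and $B$. By Menger's theorem, $A$ and $B$ are then disconnected in $G_{c'/d}$ with conditional probability at least $(1-c'/c)^{\eps\lambda/d}$. By Proposition~\ref{prop: sharp}, the supposed event has probability at most $(1-c'/c)^{-\eps\lambda/d}\e^{-\eps_1\lambda/d}$. This is at most $\e^{-\eps\lambda/d}$ for small $\eps$.
\end{proof}

\section{Vertex-transitive graphs}\label{s: transitive}
\subsection{Isoperimetry}
Much sharper forms of the next lemma follow from the structure theory of transitive graphs, see Tessera and Tointon~\cite{TT}. We give an elementary proof of what we need, by a packing argument in the spirit of Benjamini, Finucane and Tessera~\cite{BFT}. All implicit constants in this subsection are absolute.

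\begin{lemma}\label{l: transitive}
Let $G$ be a connected vertex-transitive graph of degree $d$, and let $S$ be a finite set with $d/2\le|S|\le|V|/2$.
\begin{enumerate}[label=\upshape(\alph*)]
\item If $G$ is infinite and not quasi-isometric to $\mathbb Z$, then $|\partial S|=\Omega\big(d(|S|/d)^{1/5}\big)$.
\item If $G$ has $n$ vertices, then $|\partial S|=\Omega\big(\min\{d(|S|/d)^{1/5},\,n/\diam(G)\}\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v(r)$ be the number of vertices in a ball of radius $r$. A \emph{tripod of size $R$} consists of a geodesic of length $2R$ with midpoint $x$, together with a vertex $z$ at distance exactly $R$ both from $x$ and from the geodesic.

Set $r_j=(3^j-1)/2$. Given a tripod of size $3^j$, consider the balls of radius $r_j$ around $x$, $z$ and the two ends of the geodesic. They are disjoint and lie in the ball of radius $r_{j+1}$ around $x$. Hence $v(r_{j+1})\ge4v(r_j)$.

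Let $R$ be the least number of the form $3^j$, $j\ge1$, for which there is no tripod of size $R$, and let $R=\infty$ if there is no such number. Since $v(r_1)>d$ and $\log_34>5/4$, we obtain
\begin{equation}\label{eq: growth}
v(r)=\Omega(dr^{5/4})\qquad\text{for }1\le r\le100R.
\end{equation}

In case (a), $G$ contains a bi-infinite geodesic, by transitivity and compactness. As $G$ is not quasi-isometric to $\mathbb Z$, there are vertices at every distance from this geodesic. Thus $R=\infty$. The least $r$ with $v(r)\ge2|S|$ is then $O((|S|/d)^{4/5})$, and Lemma~\ref{l: CSC} applies.

In case (b), write $\Delta=\diam(G)$. We claim that
\begin{equation}\label{eq: thin}
v(100R)=\Omega(Rn/\Delta).
\end{equation}
The minimality of $R$ gives $R\le3\Delta$. So \eqref{eq: thin} is clear if $\Delta\le100R$, since then $v(100R)=n$.

Otherwise, take a geodesic $\Gamma$ of length $\Delta$ with a middle vertex $x$, and let $Q$ be the ball of radius $\Delta/4$ around $x$. No vertex of $Q$ is at distance exactly $R$ from $\Gamma$. Indeed, its nearest vertex on $\Gamma$ would be at distance at least $\Delta/4-R-1\ge R$ from both ends of $\Gamma$, producing a tripod of size $R$. Since $Q$ is connected and contains $x$, all of $Q$ lies within distance $R$ of $\Gamma$.

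Hence $Q$ is covered by $O(\Delta/R)$ balls of radius $2R$, and also by $O(1)$ balls of radius $s=\lfloor\Delta/8\rfloor$. By transitivity, every ball of radius $2s$ is covered by $O(1)$ balls of radius $s$. A ball of radius $(i+1)s$ is the $s$-neighbourhood of a ball of radius $is$, and $\Delta\le9s$. So, by induction on $i$, the whole graph is covered by $O(1)$ balls of radius $s$. Therefore $n=O(|Q|)=O(v(2R)\Delta/R)$, which proves \eqref{eq: thin}.

For $100R\le r\le\Delta$, a ball of radius $r$ contains $\Omega(r/R)$ disjoint balls of radius $100R$ centred along a geodesic. Together with \eqref{eq: growth} and \eqref{eq: thin}, this gives $v(r)=\Omega(r\min\{dr^{1/4},n/\Delta\})$ for all $1\le r\le\Delta$. The least $r$ with $v(r)\ge2|S|$ is thus $O(\max\{(|S|/d)^{4/5},|S|\Delta/n\})$, and Lemma~\ref{l: CSC} applies again.
\end{proof}

\subsection{Proof of Theorem \ref{th: transitive}}
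In both parts of the theorem, Lemma~\ref{l: transitive} gives
\begin{equation}\label{eq: transitive iso}
|\partial S|=\Omega\big(d\Log^a(|S|/d)\big)\qquad\text{for every finite $S$ with $d/2\le|S|\le|V|/2$.}
\end{equation}
In part (a), we take $a=2$ and the implicit constant is absolute. Non-empty sets of size less than $d/2$ have at least $d/2$ boundary edges. So Theorem~\ref{th: universal} applies with $\kappa=\Omega(d)$ and gives $p_c(G)=O(1/d)$.

Suppose that $\lambda_*/d\to\infty$, and fix $a'\in(1,a)$. A weighted geometric mean of \eqref{eq: transitive iso} and $|\partial S|\ge\lambda_*$ gives
\[|\partial S|=\Omega\big((\lambda_*/d)^{1-a'/a}\,d\Log^{a'}(|S|/d)\big).\]
Thus Theorem~\ref{th: main} applies, which proves the `if' direction of both parts.

Conversely, suppose that, along a subsequence, there is a finite set $S$ with $d/2\le|S|\le|V|/2$ and $|\partial S|\le Kd$ for a constant $K$. Let $k=\lfloor d^{1/3}\rfloor$.

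In part (a), choose $c>1$ so close to $1$ that $cKy(c)<1$, and let $p=c/d$. By Lemma~\ref{l: local}, the component of any $x\in S$ in $G_p[S]$ has expected order at most $k+(y(c)+o(1))|S|$. Hence
\[\frac1{|S|}\sum_{u\in S}\varphi_p(u,S)\le\frac{p|\partial S|}{|S|}\big(k+(y(c)+o(1))|S|\big)\le cKy(c)+o(1)<1.\]
By Lemma~\ref{l: DT}, $dp_c(G)\ge c$ for all large $d$ in the subsequence, so $dp_c(G)\not\to1$.

In part (b), suppose for contradiction that \whp\ $|L_1|=(y+o(1))n$. With $\cB$ as in Lemma~\ref{l: local}, \whp\ the largest component is unique and $|\cB\setminus L_1|=o(n)$. By transitivity, $\PP(u\in\cB\setminus L_1)=o(1)$ for every vertex $u$. Applying Markov's inequality and Lemma~\ref{l: local} to $T=S$ and to $T=V\setminus S$, we see that \whp\ $L_1$ meets both of these sets. So \whp\ some edge of $\partial S$ is open. However, all of these edges are closed with probability at least $(1-c/d)^{Kd}=\e^{-cK}+o(1)$, a contradiction. \qed

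\end{document}
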